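\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}
\newcommand{\one}{\mathbf 1}
\newcommand{\PP}{\mathbf P}
\newcommand{\EE}{\mathbf E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cX}{\mathcal X}

\title{A note on a restricted type maximal inequality\\ for rearranged orthonormal systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that any $N$ orthonormal functions, with no assumption on their size, can be put in a single order in which the maximal partial sum of every subfamily $A$ has $L^2$ norm at most $\exp(C\sqrt{\log\log N})\,|A|^{1/2}$. For coefficients of comparable size, a rearrangement therefore removes every power of the logarithm from the Rademacher--Menshov inequality.
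\end{abstract}

\section{Introduction and statement of main result}

Let $\phi_1,\dots,\phi_N$ be real orthonormal random variables. We write $\|\cdot\|$ for the $L^2$ norm, $|a|_2$ for the Euclidean norm of $a\in\mathbb R^N$ and $\log$ for the logarithm to base $2$. For a permutation $\pi$ of $\{1,\dots,N\}$ set
\[
M_\pi(a)=\max_{1\le t\le N}\Biggl|\sum_{i=1}^t a_{\pi(i)}\phi_{\pi(i)}\Biggr| .
\]
According to the Rademacher--Menshov inequality (cf.\ \cite{KS}), for all $\pi$ and $a$,
\begin{equation}\label{RM}
\|M_\pi(a)\|\le(2+\log N)\,|a|_2 .
\end{equation}
Menshov's example shows that the order $\log N$ can be attained, even when all the coefficients are equal. Kolmogorov's rearrangement problem and Garsia's conjecture concern how much can be gained by choosing $\pi$ well. We recall three results in this direction.

\begin{example}
Garsia \cite{G64} proved that for each $a$ there is a $\pi$, depending on $a$, such that $\|M_\pi(a)\|\le C|a|_2$. He conjectured in \cite{G70} that one permutation serves for all $a$.
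\end{example}

\begin{example}\label{exB}
Suppose that $|\phi_i|\le B$ for all $i$. Bourgain \cite{B} proved that there is a $\pi$ such that, for all $a$,
\[
\|M_\pi(a)\|\le C_B(\log\log N)\,|a|_2 .
\]
He noted that a uniform bound in $L^p$ for some $p>2$ is also sufficient.
\end{example}

\begin{example}\label{exL}
Lewko \cite{L} recently disproved Garsia's conjecture. His Theorem 2 provides $\{-1,1\}$-valued systems for which every $\pi$ admits an $a\ne0$ with $\|M_\pi(a)\|\ge c(\log\log N)|a|_2$. The vectors $a$ in his proof have at most $\log N$ nonzero entries.
\end{example}

The last two examples determine what happens for bounded systems. For general systems, Lewko \cite[Section 6]{L} asks whether a rearrangement can improve (\ref{RM}) even to $o(\log N)$. We consider the restricted type form of the problem, in which $a$ runs through the indicator vectors $\one_A$ of all subsets $A$. This class contains the coefficients of Menshov's example. We shall prove that in this form the correct power of $\log N$ is zero, with no hypothesis besides orthonormality.

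\begin{theorem}\label{T}
There is an absolute constant $C_0$ with the following property. Let $N\ge4$, let $\phi_1,\dots,\phi_N$ be orthonormal and put $G_N=2^{C_0\sqrt{\log\log N}}$. Then, for all but a fraction of at most $1/N$ of the permutations $\pi$,
\begin{equation}\label{main}
\|M_\pi(\one_A)\|\le G_N\,|A|^{1/2}\qquad\text{for every }A\subset\{1,\dots,N\}.
\end{equation}
\end{theorem}

\begin{remark}
We have $G_N=O((\log N)^\varepsilon)$ for every $\varepsilon>0$. No bounded sequence can take the place of $G_N$, even for the best $\pi$. Indeed, Example \ref{exL} and the proof of Corollary \ref{C1} below give the lower bound $c\sqrt{\log\log N}$. We have not determined whether a power of $\log\log N$ suffices.
\end{remark}

\begin{remark}
The closest earlier result is that of Example \ref{exB}. Like Bourgain, we split the system into random classes and apply (\ref{RM}) to the class sums. His estimate inside a class uses the size of the functions, and we replace it by a counting argument. The ingredients we borrow are Maurey's sampling method \cite{P}, the idea of locating a set from a small sample of it, as in the container method \cite{BMS,KW}, and counting by description length \cite{LV}.
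\end{remark}

\begin{remark}
The proof applies to complex-valued systems if inner products are replaced by their real parts.
\end{remark}

Theorem \ref{T} has the following consequences for other coefficients and for almost sure convergence. By a \emph{dyadic range} we mean an interval $(2^u,2^{u+1}]$ with $u\in\mathbb Z$.

\begin{corollary}\label{C1}
Let $\pi$ satisfy (\ref{main}). If the nonzero $|a_i|$ lie in $s$ dyadic ranges, then
\begin{equation}\label{ranges}
\|M_\pi(a)\|\le4G_N\sqrt s\,|a|_2 .
\end{equation}
If $a$ has at most $k$ nonzero entries, then $\|M_\pi(a)\|\le(1+4G_N\sqrt{2+\log k})\,|a|_2$.
\end{corollary}

\begin{corollary}\label{C2}
There is an absolute constant $C$ such that every infinite orthonormal sequence has a rearrangement $\psi_1,\psi_2,\dots$ with the following property. The series $\sum a_i\psi_i$ converges with probability $1$ whenever the nonzero $|a_i|$ form a nonincreasing sequence and
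\begin{equation}\label{weyl}
\sum_{i\ge4}a_i^2\,2^{C\sqrt{\log\log i}}<\infty .
\end{equation}
\end{corollary}

\begin{remark}
With $k=N$, Corollary \ref{C1} gives the factor $(\log N)^{1/2+o(1)}$ for arbitrary coefficients, so Lewko's question has a positive answer. Theorem \ref{T} shows that any power of $\log N$ that remains is due to the spread of the coefficients. We do not determine the best power for arbitrary coefficients.
\end{remark}

\begin{remark}
Tandori \cite{T} proved that, for nonincreasing $|a_i|$, the condition $\sum a_i^2\log^2i<\infty$ is necessary if the series is to converge almost surely for every orthonormal sequence. Corollary \ref{C2} needs only (\ref{weyl}), and it allows arbitrary signs and gaps. For instance, let $i_1<i_2<\cdots$ satisfy $\log\log i_k=O(\log\log k)$. Then Kronecker's lemma gives
\[
\psi_{i_1}+\dots+\psi_{i_k}=o\bigl(k^{1/2}(\log k)^{1/2+\varepsilon}\bigr)
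\]
with probability $1$, where (\ref{RM}) gives the exponent $3/2+\varepsilon$.
\end{remark}

Section \ref{s2} contains the proof of Theorem \ref{T}, and Section \ref{s3} those of the corollaries.

\section{Proof of theorem}\label{s2}

We shall assign to each set of indices a description length. A random class contains no set with a very short description, whereas large maximal sums will allow us to shorten descriptions. An induction on the number of dyadic scales then limits the size of the maximal sums.

Below, $C$ denotes an absolute constant that may change from line to line, and $\PP$ and $\EE$ refer only to auxiliary random choices. By (\ref{RM}) we may assume that $N$ is large. Put
\[
L=\lceil\log N\rceil+2,\qquad \ell=\log L,\qquad K=\lceil2^{\sqrt\ell}\,\rceil,\qquad D=K^4 .
\]
Let $J=K^n$ be the least power of $K$ with $J\ge L$. Then $n\le\sqrt\ell+1$ and $J\le L^2$.

We index the functions by $V=\{0,\dots,N-1\}$. A \emph{dyadic interval} is a set of integers of the form $[u2^v,(u+1)2^v)\subset[0,2^J)$. If $I$ is a dyadic interval with $|I|\ge2^d$, let $T_d(I)$ be the set of left endpoints of its $2^d$ equal parts. For $A\subset V$ define
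\[
S_t(A)=\sum_{i\in A,\ i<t}\phi_i,\qquad M_d(A,I)=\max_{t\in T_d(I)}|S_t(A\cap I)| .
\]

\subsection*{Step 1: Removing a predictable set}

\begin{lemma}\label{lem}
Let $v_i$, $i\in V$, be vectors in a real Hilbert space such that $\|\sum a_iv_i\|\le L|a|_2$ for all $a$, and let $m\ge1$ be an integer. There is a family of at most $2^{C\ell m}$ subsets of $V$ with the following property. Every $Y\subset V$ with $|Y|\le m$ contains a member $X$ of the family such that, for some partition of $Y\setminus X$ into blocks $B$ of size at most $L$,
\begin{equation}\label{blocks}
\Biggl\|\sum_{i\in Y\setminus X}v_i\Biggr\|^2\le\sum_B\Biggl\|\sum_{i\in B}v_i\Biggr\|^2+2m .
\end{equation}
\end{lemma}

\begin{proof}
We construct $X$ from $Y$ and count the possible outcomes. The Gram matrix $\Gamma$ of the $v_i$ has norm at most $L^2$. Put $q=L^{-6}$, and join distinct $i,i'\in V$ by an edge if $|\Gamma_{ii'}|>q$. Since $\sum_{i'}\Gamma_{ii'}^2\le L^4$, all degrees are at most $L^{16}$.

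Let $X_0$ be the union of the components of size greater than $L$ in the graph induced on $Y$. There are at most $m/L$ of these, so a list containing one root from each can be chosen in at most $(N+1)^{m/L}\le2^m$ ways. A component with $s$ vertices is traversed by a walk of length $2s-2$ from its root. Hence there are at most $2^m(L^{16}+1)^{2m}$ possibilities for $X_0$.

Put $Y_0=Y\setminus X_0$, and let $B(i)$ be the component of $i\in Y_0$. Given $Y_\nu\subset Y_0$, set
\[
y_i=\sum_{i'\in Y_\nu\setminus B(i)}\Gamma_{ii'},\qquad i\in Y_\nu .
\]
If $\sum y_i\le2m$, stop and take $X=Y\setminus Y_\nu$. Then (\ref{blocks}) holds with the blocks $B(i)\cap Y_\nu$. Otherwise let $U_\nu=\{i\in Y_\nu:y_i>1\}$ and $Y_{\nu+1}=Y_\nu\setminus U_\nu$. The restriction of $\Gamma$ to $Y_\nu$ and its block diagonal part are both positive semidefinite with norm at most $L^2$. Therefore $|y|_2\le L^2\sqrt m$, and
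\[
m<\sum_{i\in U_\nu}y_i\le L^2\sqrt{m|U_\nu|} .
\]
Thus $|U_\nu|>m/L^4$, and there are fewer than $L^4$ removals.

It remains to count the possibilities for $\bigcup_\nu U_\nu$. For $\sigma\subset V$ let
\[
W(\sigma)=\{i\in V:|(\Gamma\one_\sigma)_i|>q/2\},\qquad\text{so that}\quad|W(\sigma)|\le4L^4|\sigma|/q^2 .
\]
Fix $i\in U_\nu$, and form $\sigma$ by keeping each element of $Y_\nu$ independently with probability $q$. The variable $\zeta=\sum_{i'\in\sigma\setminus B(i)}\Gamma_{ii'}$ has mean $\mu=qy_i>q$, and its independent summands are bounded by $q$. If $w$ is its variance, then
\[
\EE\zeta^4\le8(\mu^4+3w^2+q^2w)\le24(\EE\zeta^2)^2 .
\]
The Paley--Zygmund inequality gives $\PP\{|\zeta|>q/2\}\ge3/128$. Each of the events $\{\sigma\cap B(i)\ne\emptyset\}$ and $\{|\sigma|>128qm\}$ has probability at most $1/128$. So with probability at least $1/128$ we have both $|\sigma|\le128qm$ and $i\in W(\sigma)$.

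Take $128L$ independent samples. Since $Ne^{-L}<1$, we see that $U_\nu$ is covered by at most $128L$ sets $W(\sigma)$ with $|\sigma|\le128qm$. All the $U_\nu$ together are therefore covered using a list of $128L^5$ such sets $\sigma$, some of which may be empty. The number of these lists is at most
\[
(N+1)^{128qm\cdot128L^5}\le2^{Cm}.
\]
For each list, the union of the $W(\sigma)$ has at most $CL^{15}m$ elements, and hence at most $(CL^{15})^m$ subsets of size at most $m$. Multiplying the counts proves the lemma.
\end{proof}

We apply the lemma to sums stopped at certain random times. To each $Z\subset V$ we attach \emph{selectors} $\tau=(\tau_1,\dots,\tau_R)$ of two kinds, defined pointwise on the probability space.

\begin{itemize}
\item[(i)] Let $I$ be a dyadic interval and $d\ge1$, with $|I|\ge2^d$. Take $R=1$, and let $\tau_1$ be the least $t\in T_d(I)$ that maximizes $|S_t(Z\cap I)|$.
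\item[(ii)] Let $I$ be a dyadic interval and $1\le d\le u$, with $|I|\ge2^{u+d}$. Divide $I$ into $2^u$ equal cells $c$, and let $t(c)$ be the largest point of $T_d(I)$ not exceeding $\min c$. Rank the cells as $c_1,c_2,\dots$ by decreasing value of $M_d(Z,c)$, breaking ties from left to right. Take $R=\min(D,2^u)$ and $\tau_\nu=t(c_\nu)$.
\end{itemize}

Each $Z$ has at most $2^{4J}$ selectors. For any one of them, (\ref{RM}) shows that the vectors
\[
v_i=R^{-1/2}\bigl(\phi_i\one\{i<\tau_\nu\}\bigr)_{\nu\le R}\in L^2\oplus\dots\oplus L^2
\]
satisfy the hypothesis of Lemma \ref{lem}. It also shows that $\|\sum_{i\in B}v_i\|\le(2+\ell)|B|^{1/2}$ when $|B|\le L$. Taking the union over the selectors, we obtain for each $Z$ and each integer $m\ge L^2$ a family $\cX(Z,m)$ of at most $2^{C\ell m}$ sets with the following property. For every selector $\tau$ of $Z$ and every $Y\subset V$ with $|Y|\le m$, there is an $X\in\cX(Z,m)$ such that
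\begin{equation}\label{lin}
X\subset Y\qquad\text{and}\qquad\Bigl\|\max_{\nu\le R}|S_{\tau_\nu}(Y\setminus X)|\Bigr\|\le C\ell\sqrt{Rm} .
\end{equation}
We fix these families and number the members of each.

\subsection*{Step 2: Descriptions and random classes}

We describe subsets of $V$ by binary words, defined recursively. The first two bits of a word say which of the following forms the rest takes.
\begin{itemize}
\item[(a)] A string of $L$ bits naming a set with at most one element.
\item[(b)] Words for two sets. This describes their union.
\item[(c)] A word for $Z$, followed by $|Z|$ bits naming a subset of $Z$.
\item[(d)] A word for $Z$, then an integer $m\ge L^2$ written as $m$ ones and a zero, then $\lceil\log|\cX(Z,m)|\rceil$ bits naming a member of $\cX(Z,m)$.
\end{itemize}
By induction on length, a word can be decoded, and its end recognized, when read from left to right. Let $\kappa(X)$ be $2$ plus the length of the shortest word for $X$. At most $2^b$ sets satisfy $\kappa(X)\le b$. We always have $\kappa(X)\ge L+4$, with equality if $|X|\le1$. Moreover,
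\begin{align}
\kappa(X\cup X')&\le\kappa(X)+\kappa(X'),\label{k1}\\
\kappa(X)&\le\kappa(Z)+|Z|+2\qquad\text{if }X\subset Z,\label{k2}\\
\kappa(X)&\le\kappa(Z)+C\ell m\qquad\quad\text{if }X\in\cX(Z,m).\label{k3}
\end{align}

For $0\le g\le n$ put $e_g=\lceil\ell\rceil D^{\,n+1-g}$. A nonempty set $X$ is called \emph{$g$-cheap} if $\kappa(X)\le e_g|X|$. By (\ref{k1}), a disjoint union of $g$-cheap sets is $g$-cheap. Since $e_0\ge L+4$, every nonempty set is $0$-cheap. For $0\le g<n$, we say that $A$ has \emph{type $g$} if it has no $(g+1)$-cheap subset. This property passes to subsets of $A$.

Color the elements of $V$ independently and uniformly with $2^{4e_n}$ colors. An $n$-cheap set of size $s$ must have $e_ns\ge L$. As $e_n<L$ for large $N$, this forces $s\ge2$. There are at most $2^{e_ns}$ such sets, and each is monochromatic with probability $2^{-4e_n(s-1)}\le2^{-2e_ns}$. Hence
\begin{equation}\label{color}
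\PP\{\text{some color class is not of type }n-1\}\le\sum_{s\ge L/e_n}2^{-e_ns}\le2^{1-L}\le\frac1N .
\end{equation}

\subsection*{Step 3: Induction on the number of scales}

For $0\le j\le n$ and $0\le g<n$, let $G(j,g)$ be the least constant such that
\[
\|M_{K^j}(A,I)\|\le G(j,g)\,|A|^{1/2}
\]
for all dyadic intervals $I$ with $|I|\ge2^{K^j}$ and all $A\subset V\cap I$ of type $g$. By orthonormality, $G(0,g)\le1$. We claim that, for $j<n$ and $g_*<n$,
\begin{equation}\label{rec}
G(j+1,g_*)\le C\sum_{g=0}^{g_*}\bigl(G(j,g)+\ell K^{12}\bigr).
\end{equation}

Put $d=K^j$. Fix a dyadic interval $I_*$ with $|I_*|\ge2^{Kd}$ and a set $A\subset V\cap I_*$ of type $g_*$. For $0\le r\le K$, let $\cP_r$ be the partition of $I_*$ into $2^{(K-r)d}$ equal intervals. For $t\in T_{Kd}(I_*)$, let $t_r$ be the left endpoint of the member of $\cP_r$ that contains $t$. Then
\begin{equation}\label{split}
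S_t(A)=\sum_{r=1}^KF_r(A,t),\qquad\text{where}\quad F_r(W,t)=\sum_{i\in W,\ t_r\le i<t_{r-1}}\phi_i .
\end{equation}
If $t\in I\in\cP_r$, then $|F_r(W,t)|\le M_d(W,I)$.

Next we record how cheaply the elements of $A$ can be described at each scale. For $0\le g\le g_*+1$ and $I\in\cP_r$ we choose $H_g(I)\subset A\cap I$, successively for $r=0,\dots,K$. It is a maximal set, under inclusion, among the subsets of $A\cap I$ that are empty or $g$-cheap and that contain $H_g(c)$ for all $c\in\cP_{r-1}$ with $c\subset I$. The last condition is void for $r=0$. The choice is possible because disjoint unions of $g$-cheap sets are $g$-cheap. For the same reason, $(A\cap I)\setminus H_g(I)$ has no $g$-cheap subset. Note that $H_0(I)=A\cap I$ and $H_{g_*+1}(I)=\emptyset$.

For $i\in A\cap I$ with $I\in\cP_r$, let $\gamma_r(i)$ be the largest $g$ such that $i\in H_g(I)$. Then
\[
0\le\gamma_0(i)\le\gamma_1(i)\le\dots\le\gamma_K(i)\le g_* .
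\]
Suppose that $\gamma_r=g$ on a set $W\subset A$ and that $I\in\cP_r$. Then $W\cap I$ lies in $H_g(I)$ and misses $H_{g+1}(I)$. Using (\ref{k2}), we get
\begin{equation}\label{two}
W\cap I\text{ has type }g,\qquad\text{and}\quad\kappa(W\cap I)\le2e_g|A\cap I|\ \text{ if }W\cap I\ne\emptyset .
\end{equation}

We shall use the following sampling procedure twice. Let $\gamma_r=g$ on $W$, and let $I$ be a union of cells of $\cP_r$ with $m=|A\cap I|\ge L^2$. Keep each of these cells independently with probability $p=D^{-2}$, and let $Z$ be the union of the sets $W\cap c$ over the kept cells $c$. By (\ref{k1}) and (\ref{two}), $\EE\kappa(Z)\le L+4+2pe_gm$. So with probability at least $2/3$,
\begin{equation}\label{cheapZ}
\kappa(Z)\le3(L+4)+6pe_gm .
\end{equation}
Assume (\ref{cheapZ}), and let $X\in\cX(Z,m)$ have type $g$. Then (\ref{k3}) gives $e_{g+1}|X|\le\kappa(X)\le6pe_gm+C\ell m$. Since $e_g=De_{g+1}$ and $e_{g+1}\ge\ell D$, it follows that
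\begin{equation}\label{smallX}
|X|\le Cm/D .
\end{equation}

Now fix $g\le g_*$, and write
\[
G=G(j,g),\qquad\eta=GD^{-1/2}+\ell D^{5/2}.
\]
For $1\le r\le K$, divide $\{i\in A:\gamma_r(i)=g\}$ into the sets
\[
O_{r,g}=\{i\in A:\gamma_{r-1}(i)=\gamma_r(i)=g\},\qquad A_{r,g}=\{i\in A:\gamma_{r-1}(i)<\gamma_r(i)=g\}.
\]

\medskip
\emph{Case 1: the sets $O_{r,g}$.} We show that
\begin{equation}\label{c1}
\Bigl\|\max_t|F_r(O_{r,g},t)|\Bigr\|\le C\eta|A|^{1/2}.
\end{equation}
Fix $I\in\cP_r$, and put $m=|A\cap I|$ and $Y=O_{r,g}\cap I$. It suffices to prove that $\|M_d(Y,I)\|\le C\eta\sqrt m$, since we may then sum the squares over $I$. If $m<L^2$, this follows from (\ref{RM}) applied to the functions indexed by $Y$.

If $m\ge L^2$, sample the cells of $\cP_{r-1}$ in $I$, with $W=O_{r,g}$, and let
\[
\Delta=\max_{t\in T_d(I)}|S_t(Y)-p^{-1}S_t(Z)| .
\]
At each point of the probability space, $\Delta$ is the maximal partial sum of independent centered variables, one for each cell. Doob's inequality and orthonormality give
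\[
\EE\|\Delta\|^2\le\frac4p\sum_c\Biggl\|\sum_{i\in Y\cap c}\phi_i\Biggr\|^2\le\frac{4m}p .
\]
We may thus fix a sample for which (\ref{cheapZ}) holds and $\|\Delta\|^2\le12m/p$.

Let $\tau_1$ be the selector of kind (i) determined by $Z$, $I$ and $d$, and take $X$ from (\ref{lin}). Then
\[
M_d(Y,I)\le|S_{\tau_1}(Y)|+2\Delta\le|S_{\tau_1}(Y\setminus X)|+M_d(X,I)+2\Delta .
\]
By (\ref{two}), $Y$ has type $g$, and hence so does $X$. Thus (\ref{smallX}) applies, and
\[
\|M_d(Y,I)\|\le C\bigl(\ell+GD^{-1/2}+D\bigr)\sqrt m\le C\eta\sqrt m .
\]

\medskip
\emph{Case 2: the sets $A_{r,g}$.} Two of these cannot make large contributions at the same time $t$. More precisely, we show that for $r<r'$,
\begin{equation}\label{c2}
\Bigl\|\max_t\min\bigl\{|F_r(A_{r,g},t)|,\ |F_{r'}(A_{r',g},t)|\bigr\}\Bigr\|\le C\eta|A|^{1/2}.
\end{equation}
Fix $I\in\cP_{r'}$, and put $m=|A\cap I|$ and $Y=A_{r',g}\cap I$. By (\ref{two}), $Y$ has type $g$. Let $c$ run through the cells of $\cP_r$ in $I$, and define $t(c)$ as in (ii), with $u=(r'-r)d$. Put
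\[
P_c=M_d(A_{r,g},c),\qquad Q_c=S_{t(c)}(Y).
\]
For $t\in c$ we have $|F_r(A_{r,g},t)|\le P_c$ and $F_{r'}(A_{r',g},t)=Q_c$. Summing squares over $I$ again, it suffices to prove that
\begin{equation}\label{c2loc}
\Bigl\|\max_c\min\{P_c,|Q_c|\}\Bigr\|\le C\eta\sqrt m .
\end{equation}
As before, (\ref{RM}) allows us to assume that $m\ge L^2$.

At each point of the probability space, rank the cells by decreasing $P_c$, breaking ties from left to right. Call the first $\min(D,2^u)$ cells \emph{leading}. Every other cell has $P_c^2\le D^{-1}\sum_{c'}P_{c'}^2$, and (\ref{two}) gives $\sum_c\|P_c\|^2\le G^2m$. Hence the left side of (\ref{c2loc}) is at most $G\sqrt{m/D}+\|Q\|$, where $Q$ is the maximum of $|Q_c|$ over the leading cells. We may assume that $\|Q\|>0$.

Let $h_c=Q_c/\|Q\|$ on the event that $c$ is the leftmost leading cell with $|Q_c|=Q$, and let $h_c=0$ elsewhere. These functions have disjoint supports, and $\sum_c\|h_c\|^2=1$. For $i\in Y$ set
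\[
b_{ic}=\langle\phi_i,h_c\rangle\one\{i<t(c)\},\qquad b_i=\sum_cb_{ic}.
\]
Bessel's inequality gives $\sum_{i,c}b_{ic}^2\le1$. Also $\|Q\|=\sum_{i\in Y}b_i$, and for every $X\subset Y$,
\begin{equation}\label{bX}
\sum_{i\in X}b_i=\sum_c\langle S_{t(c)}(X),h_c\rangle\le\|M_d(X,I)\|\le G|X|^{1/2}.
\end{equation}

Sample the cells $c$, with $W=A_{r,g}$, and put $\hat b_i=p^{-1}\sum_{c\text{ kept}}b_{ic}$. Then $\EE\sum_i(\hat b_i-b_i)^2\le1/p$. Fix a sample for which (\ref{cheapZ}) holds and
\begin{equation}\label{var}
\sum_{i\in Y}(\hat b_i-b_i)^2\le3/p .
\end{equation}
Let $\tau$ be the selector of kind (ii) determined by $Z$, $I$, $d$ and $u$, and take $X$ from (\ref{lin}).

The quantity $M_d(Z,c)$ equals $P_c$ if $c$ is kept and vanishes otherwise. So the rank of a kept cell can only improve on passing from $P_c$ to $M_d(Z,c)$. It follows that, wherever a kept cell $c$ has $h_c\ne0$, the time $t(c)$ is one of the $\tau_\nu$. By (\ref{lin}),
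\begin{equation}\label{hat}
\sum_{i\in Y\setminus X}\hat b_i=\frac1p\sum_{c\text{ kept}}\langle S_{t(c)}(Y\setminus X),h_c\rangle\le\frac{C\ell\sqrt{Dm}}p .
\end{equation}
Combining (\ref{smallX}), (\ref{bX}), (\ref{var}) and (\ref{hat}), we obtain
\begin{align*}
\|Q\|&=\sum_{i\in X}b_i+\sum_{i\in Y\setminus X}(b_i-\hat b_i)+\sum_{i\in Y\setminus X}\hat b_i\\
&\le C\bigl(GD^{-1/2}+D+\ell D^{5/2}\bigr)\sqrt m\le C\eta\sqrt m .
\end{align*}
This proves (\ref{c2loc}), and with it (\ref{c2}).

\medskip
We now combine the two cases. Since $\gamma_r(i)$ is nondecreasing in $r$, the sets $A_{1,g},\dots,A_{K,g}$ are disjoint. So by (\ref{two}),
\begin{equation}\label{diag}
\Bigl\|\max_r\max_t|F_r(A_{r,g},t)|\Bigr\|^2\le\sum_{r=1}^K\sum_{I\in\cP_r}G^2|A_{r,g}\cap I|\le G^2|A| .
\end{equation}
Any numbers $x_1,\dots,x_K$ satisfy
\[
|x_1+\dots+x_K|\le\max_r|x_r|+\sum_{r<r'}\min\{|x_r|,|x_{r'}|\}.
\]
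We apply this with $x_r=F_r(A_{r,g},t)$. By (\ref{c1}), (\ref{c2}) and (\ref{diag}),
\[
\Biggl\|\max_t\Biggl|\sum_{r=1}^KF_r(O_{r,g}\cup A_{r,g},t)\Biggr|\Biggr\|\le(G+CK^2\eta)|A|^{1/2}\le C(G+\ell K^{12})|A|^{1/2},
\]
where we used $D=K^4$. For each $r$, the sets $O_{r,g}\cup A_{r,g}$, $0\le g\le g_*$, partition $A$. Summing over $g$ and using (\ref{split}) gives (\ref{rec}).

Since $\sum_{g\le g_*}2^g<2^{g_*+1}$, induction on $j$ in (\ref{rec}) yields an absolute constant $C_1$ such that
\begin{equation}\label{solved}
G(j,g)\le C_1^{\,j}\,2^g\,\ell K^{12}\qquad\text{for }0\le j\le n,\ 0\le g<n .
\end{equation}

\subsection*{Step 4: The permutation}

Take the random coloring of Step 2. Let $\pi$ list the color classes one after another, each in its original order. By (\ref{color}), with probability at least $1-1/N$ all the classes have type $n-1$. Suppose that this is so.

Let $A\subset V$, and let $A^{(1)},A^{(2)},\dots$ be its intersections with the classes. A partial sum in the order $\pi$ consists of several complete sets $A^{(x)}$, followed by an initial segment of the next one. The sums over the $A^{(x)}$ are orthogonal, and there are at most $2^{4e_n}$ of them. Hence (\ref{RM}) gives
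\begin{align*}
\|M_\pi(\one_A)\|&\le(2+4e_n)|A|^{1/2}+\Biggl(\sum_x\bigl\|M_J\bigl(A^{(x)},[0,2^J)\bigr)\bigr\|^2\Biggr)^{1/2}\\
&\le\bigl(2+4e_n+G(n,n-1)\bigr)|A|^{1/2}.
\end{align*}
Recall that $e_n=\lceil\ell\rceil K^4$, $K\le2^{\sqrt\ell+1}$ and $n\le\sqrt\ell+1$. By (\ref{solved}), the last factor is at most $2^{C\sqrt\ell}$, which proves (\ref{main}).

The argument holds for every initial ordering of the functions. If we choose that ordering uniformly at random, independently of the colors assigned to the positions, then the final ordering is also uniform. So (\ref{main}) fails for a fraction of at most $1/N$ of all permutations. \qed

\section{Proof of corollaries}\label{s3}

We begin with Corollary \ref{C1}. Suppose that $a$ is supported on $A$ and that $|a_i|\le b$ for all $i$. The positive and negative parts of $a/b$ are convex combinations of indicators of subsets of $A$. As $M_\pi$ is a seminorm in $a$, (\ref{main}) gives
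\[
\|M_\pi(a)\|\le2G_Nb|A|^{1/2}.
\]
If all $|a_i|$ with $i\in A$ lie in $(b/2,b]$, the right side is at most $4G_N|a|_2$. Summing over $s$ dyadic ranges and using the Cauchy--Schwarz inequality proves (\ref{ranges}).

Now let $a$ have at most $k$ nonzero entries. Those with $|a_i|\le|a|_2/k$ contribute at most $|a|_2$, by the triangle inequality. The others lie in at most $2+\log k$ dyadic ranges, and the second assertion follows from (\ref{ranges}).

For Corollary \ref{C2}, put $N_j=2^{2^j}$ and $B_j=\{i:N_j<i\le N_{j+1}\}$ for $j\ge1$. Rearrange each block $B_j$ according to Theorem \ref{T}, and call the resulting sequence $\psi_1,\psi_2,\dots$. Given coefficients as in the statement, set
\[
\alpha_j^2=\sum_{i\in B_j}a_i^2,\qquad M^{(j)}=\max_{t\in B_j}\Biggl|\sum_{N_j<i\le t}a_i\psi_i\Biggr| .
\]
The terms with $|a_i|\le\alpha_j/N_{j+1}$ contribute at most $\alpha_j$ to $\|M^{(j)}\|$. Group the remaining terms by the dyadic range of $|a_i|$. There are at most $2^{j+1}+2$ groups, and by monotonicity they lie in disjoint intervals of indices. Apply (\ref{RM}) to the group sums and (\ref{ranges}), with $s=1$, inside each group. Summing the squares of the latter bounds, we get
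\[
\|M^{(j)}\|\le\bigl(j+5+4\cdot2^{C_0\sqrt{j+1}}\bigr)\alpha_j\le j^{-1}2^{C'\sqrt j}\alpha_j
\]
for an absolute constant $C'$.

For $i\in B_j$ we have $j<\log\log i$. So if (\ref{weyl}) holds with $C=2C'$, the Cauchy--Schwarz inequality gives $\sum_j\|M^{(j)}\|<\infty$. Then $\sum_jM^{(j)}<\infty$ with probability $1$, and on this event the partial sums of $\sum a_i\psi_i$ form a Cauchy sequence. \qed

\end{document}
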